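\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R^{n+1}}
\newcommand{\Hh}{\mathbb H^{n+1}}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\varOmega}
\newcommand{\al}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\f}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\Hi}{H_\infty}
\newcommand{\Cp}{\mathcal C}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Inverse curvature flows and the first Robin eigenvalue]{Inverse Curvature Flows and the First Robin Eigenvalue in Hyperbolic and Euclidean Space}
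\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in $\Hh$ and in $\R$, $n\ge2$, the ball is the unique maximizer of the first Robin eigenvalue with negative boundary parameter among all bounded Lipschitz domains of given surface area. No convexity or topological condition is imposed. The main tool is a sharp Minkowski inequality for arbitrary smooth domains in $\Hh$, which we derive from an inverse curvature flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An expanding curvature flow compares a hypersurface with a sphere by carrying it to infinity, where the geometry is simpler. Gerhardt \cite{Ge} showed that this works for star-shaped hypersurfaces in hyperbolic space: the leaves of an inverse curvature flow exist for all time, stay between two expanding spheres, and have principal curvatures tending to $1$. Here we apply this idea to an eigenvalue problem.

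Let $N$ be $\Hh$ or $\R$, and let $\Om\subset N$ be a non-empty bounded open set with Lipschitz boundary. For $\s>0$, the lowest eigenvalue of the Robin problem
\begin{equation}
-\Delta u=\lambda u\quad\text{in }\Om,\qquad \pa_\nu u-\s u=0\quad\text{on }\pa\Om,
\end{equation}
with negative boundary parameter $-\s$ is
\begin{equation}\label{Ray}
\lambda_1(\Om,\s)=\min_{0\ne u\in H^1(\Om)}
\frac{\int_\Om\abs{\nabla u}^2-\s\int_{\pa\Om}u^2}{\int_\Om u^2}.
\end{equation}

The ball does not maximize $\lambda_1$ when the volume is fixed, as Freitas and Krej\v ci\v r\'\i k \cite{FK} discovered. Antunes, Freitas and Krej\v ci\v r\'\i k \cite{AFK} then proved that in the plane the disk is the maximizer when the \emph{perimeter} is fixed, and the corresponding question in higher dimensions goes back to their paper. It was answered for convex domains in $\R$ by Bucur, Ferone, Nitsch and Trombetti \cite{BFNT}, and for convex or axiconvex domains in $\mathbb R^3$ by Vikulova \cite{Vi}. In $\Hh$, Chen and Li \cite{CL} treated horospherically convex domains. We know of no earlier result for general domains in either space when $n\ge2$.

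We settle the question in both spaces, in a slightly stronger form. Denote by $P$ the perimeter and by
\begin{equation}
\Cp(\Om)=\inf\{\,P(F)\colon F\supset\Om\text{ bounded}\,\}\le\abs{\pa\Om}
\end{equation}
the least area needed to enclose $\Om$.

\begin{thm}\label{T1}
Let $n\ge2$, $\s>0$, and let $B\subset N$ be a geodesic ball with $\abs{\pa B}=\abs{\pa\Om}$ or, more generally, with $\abs{\pa B}\ge\Cp(\Om)$. Then
\begin{equation}
\lambda_1(\Om,\s)\le\lambda_1(B,\s),
\end{equation}
and equality holds only if $\Om$ is a ball congruent to $B$.
\end{thm}

The known proofs use functions of the distance to $\pa\Om$ as test functions, a method due to Payne and Weinberger \cite{PW}. It requires the total mean curvature of the inner parallel sets to be at least that of a sphere of the same area. This is false for general domains, and in $\mathbb H^3$ it is false even for convex ones, by an example of Naveira and Solanes, see \cite{GS}.

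We measure the distance from the boundary of a suitable hull of $\Om$ instead, and we count only the mean curvature in excess of that of a horosphere. Put $\Hi=n$ if $N=\Hh$ and $\Hi=0$ if $N=\R$, and define a function $\xi$ by
\begin{equation}
\xi(\abs{S})=\int_S(H-\Hi)
\end{equation}
for all geodesic spheres $S$, where $H$ is the sum of the principal curvatures. Our second result is the inequality needed for this purpose.

\begin{thm}\label{T2}
Let $n\ge2$. Every bounded open set $U\subset N$ with smooth boundary satisfies
\begin{equation}\label{Mink}
\int_{\pa U}(H-\Hi)_+\ge\xi(\Cp(U)).
\end{equation}
\end{thm}

Geodesic balls give equality. If $U\subset\Hh$ is convex, or star-shaped and strictly mean convex, then $\Cp(U)=\abs{\pa U}$; in the second case this holds because the leaves of Gerhardt's flow foliate the exterior. Then \eqref{Mink} says that spheres minimize $\int\max(H,n)$ for given area.

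To prove \eqref{Mink} we move $\pa U$ outwards with speed $1/(H-\theta)$, where $\theta$ is slightly less than $n$. As in \cite{Ge}, geodesic spheres serve as barriers and the gradient is estimated by the maximum principle. Without star-shapedness we have to work with a weak form of the flow. We do not need its limiting shape, which already for $\theta=0$ need not be round \cite{HW}. It suffices to show that a violation of \eqref{Mink} would persist until the leaves violate the isoperimetric inequality.

\begin{rem}
In $\R$ we claim no novelty for Theorem~\ref{T2}. It is a variant of results of Guan and Li \cite{GL}, Huisken, Freire and Schwartz \cite{FS}, and Agostiniani, Fogagnolo and Mazzieri \cite{AFM}. In $\Hh$ it is known for horospherically convex domains \cite{GWW}, and flows by shifted curvatures were studied for such domains in \cite{ACW,WWZ}. Our regularization is a modification of that of Huisken and Ilmanen \cite{HI}, and writing a monotonicity formula as the divergence of a vector field is an idea we take from \cite{AFM}. Weak inverse mean curvature flow has recently been applied to the Steklov eigenvalue of outward minimizing domains in \cite{GWZ}.
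\end{rem}

\section{Notation and conventions}

Throughout, $n\ge2$. Geodesic balls and spheres of radius $r$ are written $B_r$ and $S_r$. The mean curvature $\bar H=\bar H(r)$ of $S_r$ is $n\coth r$ in $\Hh$ and $n/r$ in $\R$, so that
\begin{equation}\label{Hbar}
\bar H>\Hi,\qquad \bar H'=-\tfrac1n(\bar H^2-\Hi^2).
\end{equation}
The value $\xi(\abs{S_r})$ equals $n\abs{\mathbb S^n}e^{-r}\sinh^{n-1}r$ in $\Hh$ and $n\abs{\mathbb S^n}r^{n-1}$ in $\R$. Hence $\xi$ is continuous and increasing, $\xi(0)=0$, and $\xi(a)/a$ decreases to $0$. In particular,
\begin{equation}\label{xi}
\xi(p)\ge(\bar H(r)-\Hi)\,p\qquad\text{if }0\le p\le\abs{S_r}.
\end{equation}

For sets of finite perimeter we refer to \cite{Ma}. We use compactness, lower semicontinuity, the coarea formula, the divergence theorem, and the inequality
\begin{equation}\label{sub}
P(E\cap F)+P(E\cup F)\le P(E)+P(F).
\end{equation}
We also use the isoperimetric inequality: if a bounded set $E\subset N$ and a ball $B$ have the same volume, then $P(E)\ge P(B)$, with equality only if $E$ is a ball up to a null set; for $\Hh$ see \cite{BDS}.

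Let $u$ be a smooth function with non-vanishing gradient on an open subset of $\Hh$, and set
\begin{equation}
w=\abs{\nabla u},\qquad \nu=\frac{\nabla u}w,\qquad H=\Div\nu,\qquad
e=\nabla_\nu\nu=\frac{\nabla w-w_\nu\nu}w .
\end{equation}
A subscript $\nu$ denotes the derivative in the direction $\nu$. If $h$ is the second fundamental form of the level sets, the Ricci identity gives
\begin{equation}\label{Ric}
\Div e=H_\nu+\abs h^2-n,\qquad\text{and}\qquad \abs h^2\ge\tfrac1nH^2 .
\end{equation}

\section{A priori estimates for the flow}\label{S3}

In this section $N=\Hh$. For $0<\theta<n$ we consider the flow
\begin{equation}\label{flow}
\dot x=\frac1{H-\theta}\,\nu .
\end{equation}
Spheres move with speed less than $1/(n-\theta)$ and therefore exist for all time. The level sets $\{u=t\}$ of a function $u$ solve \eqref{flow} if $\Div\nu=\theta+w$. We approximate this equation by a uniformly elliptic one.

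Let $U\ne\emptyset$ be as in Theorem~\ref{T2}, with $\bar U\subset B_{r_0}$. Choose $\rho>0$ such that $\pa U$ is touched from inside, at each of its points, by a ball of radius $\rho$ contained in $U$. Fix $T>0$ and put
\begin{equation}
\varLambda=n\coth\rho,\qquad L=r_0+\frac T{n-\theta},\qquad G=B_L\setminus\bar U .
\end{equation}
For $0<\e<1$ let
\begin{equation}
\al=\al(w)=\frac w{\sqrt{w^2+\e^2}}+\e w .
\end{equation}
Then $\al(w)\nu$ is a smooth function of $\nabla u$, also at $\nabla u=0$. On $[0,\varLambda]$ we have
\begin{equation}\label{alpha}
\al\le1+\e\varLambda,\qquad\abs{\al w-w}\le\e(1+\varLambda^2).
\end{equation}
Moreover, $\al\to1$ and $\al'\to0$ uniformly on $[\delta,\varLambda]$ as $\e\to0$, for every $\delta>0$.

\begin{lem}\label{L31}
The problem
\begin{equation}\label{reg}
\Div(\al\nu)=\al\,(\theta+w)\ \text{ in }G,\qquad u=0\ \text{ on }\pa U,\qquad u=T\ \text{ on }S_L,
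\end{equation}
has a solution $u\in C^2(\bar G)$ with $0\le u\le T$ and $w\le\varLambda$. It is smooth near every point of $\bar G$ at which $w>0$.
\end{lem}

\begin{proof}
We first solve $Qu=0$ with the same boundary values, where
\begin{equation}
Qu=\Div(\al\nu)-\al\,(\theta+\min(w,\varLambda)).
\end{equation}
The principal part has the eigenvalues $\al/w$ and $\al'$, which lie in $[\e,\e+\e^{-1}]$. The lower order term is Lipschitz in $\nabla u$ and vanishes at $\nabla u=0$. In the ball model of $\Hh$ this is a uniformly elliptic equation in divergence form whose coefficients grow linearly in the gradient. Such a Dirichlet problem has a solution in $C^{2,\beta}(\bar G)$, see \cite[Theorem 15.11]{GT}, and the maximum principle gives $0\le u\le T$. It remains to prove $w\le\varLambda$; smoothness then follows from the Schauder estimates.

If $r$ is the distance from some point and $0<\lambda\le\varLambda$, then
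\begin{equation}
Q(\lambda r)=\al(\lambda)\,(n\coth r-\theta-\lambda).
\end{equation}
Measuring $r$ from the centre of $B_L$, we see that $(n-\theta)(r-r_0)$ is a strict subsolution in $B_L\setminus\bar B_{r_0}$. It lies below $u$ on $S_{r_0}$ and equals $T$ on $S_L$. Hence $w\le n-\theta<\varLambda$ on $S_L$.

Next measure $r$ from the centre of a ball of radius $\rho$ touching $\pa U$ from inside. Then $\varLambda(r-\rho)$ is a strict supersolution in $G$. It is non-negative on $\pa U$ and at least $\varLambda(L-r_0)\ge T$ on $S_L$. Hence $w\le\varLambda$ at the point of contact, and thus on all of $\pa U$.

Finally, suppose that $w$ has an interior maximum larger than $\varLambda$. Near that point $u$ is smooth and
\begin{equation}
H=\theta+\varLambda-\frac{\al'}\al\,w_\nu .
\end{equation}
At the maximum $\nabla w=0$ and $\nabla^2w\le0$, so $H=\theta+\varLambda$, $H_\nu\ge0$ and $\Div e\le0$. By \eqref{Ric} this forces $H\le n$, a contradiction.
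\end{proof}

The next lemma is the weak form of the evolution of $\int(H-\theta)$ under \eqref{flow}.

\begin{lem}\label{L32}
Let $\psi=\chi^2$, where $\chi\in C^1([0,T])$ vanishes near $T$. Then, as $\e\to0$,
\begin{equation}\label{mon}
\begin{aligned}
-\int_G\psi'(u)\,w^2\le{}&\psi(0)\int_{\pa U}(H-\theta)_+\\
&+\int_G\psi(u)\bigl\{\tfrac{n-1}nw^2+(n-2)w+2(n-\theta)\al\bigr\}+o(1).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Fix $0<\delta<\varLambda$. Choose a smooth function $f$ on $\mathbb R$ that vanishes on $(-\infty,\delta]$, such that $f''$ is positive on $(\delta,\infty)$, is increasing near $\delta$, and satisfies
\[
\int f''=1,\qquad\int\tau f''(\tau)\,d\tau\le2\delta .
\]
Then $0\le f'\le1$ and $\tau-2\delta\le f(\tau)\le\tau_+$. On $[0,\varLambda]$ we also have
\begin{equation}\label{ff}
f\le\tau f',\qquad f'\le cf''.
\end{equation}
Constants $c$ may depend on $f$ and $\chi$, but not on $\e$. Below, $f$ and its derivatives are evaluated at $w$.

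Where $w>0$, equation \eqref{reg} reads
\begin{equation}\label{z}
z:=H-\theta-w=-\frac{\al'}\al\,w_\nu .
\end{equation}
The vector field
\begin{equation}
Z=(f+f'z)\,\nu-f'e
\end{equation}
is supported in $\{w\ge\delta\}$ and hence smooth on $\bar G$. Let $\gamma=\max_{[\delta,\varLambda]}\al'/\al$, so that $\gamma\to0$ as $\e\to0$. From \eqref{Ric} and \eqref{z} we obtain
\begin{equation}
\begin{aligned}
\Div Z&=H(f+f'z)+f''w_\nu z-f''w\abs e^2-f'(\abs h^2-n)\\
&\le H(f+f'z)-f'\bigl(\tfrac1nH^2-n\bigr)-\gamma^{-1}f''z^2 .
\end{aligned}
\end{equation}
Insert $H=\theta+w+z$ in the first two terms. By \eqref{ff}, the resulting terms that contain $z$ are bounded by $cf''(\abs z+z^2)$. The others are at most
\begin{equation}
f'\bigl\{(\theta+w)w-\tfrac1n(\theta+w)^2+n\bigr\}
\le f'\bigl\{\tfrac{n-1}nw^2+(n-2)w+2(n-\theta)\bigr\}.
\end{equation}
Since $f'\le1$ and $f'\le\al+o(1)$, it follows that
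\begin{equation}\label{divZ}
\Div Z\le\tfrac{n-1}nw^2+(n-2)w+2(n-\theta)\al-\frac{f''z^2}{2\gamma}+o(1)
\end{equation}
uniformly in $G$.

At the points of $\pa U$ where $w>0$, the vector $\nu$ is the outward normal of $U$ and $H$ is the mean curvature of $\pa U$. The divergence theorem for $\psi(u)Z$ therefore yields
\begin{equation}
-\int_G\psi'(u)\,wf=\psi(0)\int_{\pa U}(f+f'z)+\int_G\psi(u)\Div Z+\int_G\psi'(u)\,wf'z .
\end{equation}
By convexity,
\[
f(w)+f'(w)(H-\theta-w)\le f(H-\theta)\le(H-\theta)_+ .
\]
Furthermore,
\[
\abs{\psi'(u)\,wf'z}\le c\abs{\chi(u)}f''\abs z\le\psi(u)\frac{f''z^2}{2\gamma}+c\gamma ,
\]
which is absorbed by the negative term in \eqref{divZ}. This proves \eqref{mon} with $wf$ in place of $w^2$ on the left-hand side. Since $\abs{w^2-wf}\le2\delta\varLambda$ and $\delta$ is arbitrary, the lemma follows.
\end{proof}

\section{The Minkowski inequality}

We keep the notation of Section~\ref{S3} and let $\e\to0$. Define a function $W$ by
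\begin{equation}
W(\abs{S_r})=\abs{S_r}-n\abs{B_r}.
\end{equation}
The derivative of the right-hand side with respect to $r$ is $\xi(\abs{S_r})$. Hence
\begin{equation}\label{W}
W'(a)=\frac{\xi(a)}{\xi(a)+na},\qquad\lim_{a\to\infty}W(a)=\infty .
\end{equation}
In the following lemma, $A$ stands for the area of the leaves and $M$ for the integral of $H-\theta$ over them.

\begin{lem}\label{L41}
There are bounded measurable functions $A$ and $M$ on $(0,T)$, with $A$ non-decreasing, such that for almost every $t$
\begin{gather}
A\ge\Cp(U),\qquad M>0,\qquad A'\ge A+\theta\frac{A^2}M,\label{A1}\\
M(t)\le\int_{\pa U}(H-\theta)_++\frac{2(n-\theta)}\theta A(t)+\int_0^t\bigl\{\tfrac{n-1}nM+(n-2)A\bigr\},\label{A2}\\
W(A(t))\le\abs{\pa U}+\int_0^tA.\label{A3}
\end{gather}
\end{lem}

\begin{proof}
Set
\begin{equation}
v_\e(t)=\int_{G\cap\{u<t\}}\al,\qquad
A_\e(t)=\int_{\pa U}\al+\int_{G\cap\{u<t\}}\al\,(\theta+w).
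\end{equation}
These functions are non-decreasing and uniformly bounded. Testing \eqref{reg} with functions of $u$ and using the coarea formula, we find $A_\e(t)=\int_{\{u=t\}}\al$ for almost every $t$. Consequently
\begin{equation}
A_\e(t)=\int_{\pa U}\al+\theta v_\e(t)+\int_0^tA_\e,\qquad
M_\e(t):=\int_{\{u=t\}}\al w\le\varLambda A_\e(t).
\end{equation}
Along a sequence $\e\to0$, we have $A_\e\to A$ and $v_\e\to v$ pointwise, and $M_\e\to M$ weakly$^*$ in $L^\infty$. In the limit,
\begin{equation}\label{Av}
A(t)=c_0+\theta v(t)+\int_0^tA,\qquad 0\le c_0\le\abs{\pa U}.
\end{equation}

Let $E_t=\bar U\cup\{u<t\}$. By \eqref{alpha} and the coarea formula,
\[
\int_0^T\abs{P(E_t)-A_\e(t)}\,dt\le\int_G\abs{w-\al w}\to0 .
\]
We may thus assume $P(E_t)\to A(t)$ almost everywhere, which gives $A\ge\Cp(U)>0$. Since $\abs{E_t}\ge v_\e(t)/(1+\e\varLambda)$, the isoperimetric inequality shows that a ball of surface area $A(t)$ has volume at least $v(t)$. Hence $W(A)\le A-nv\le A-\theta v$, and \eqref{A3} follows from \eqref{Av}.

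For $\lambda>0$ we have $1\ge2\lambda w-\lambda^2w^2$. Multiplying by $\al$, integrating over $\{t_1\le u<t_2\}$ and passing to the limit, we get
\[
v(t_2)-v(t_1)\ge\int_{t_1}^{t_2}(2\lambda A-\lambda^2M).
\]
So, for almost every $t$, the finite number $v'(t)$ is at least $2\lambda A-\lambda^2M$ for all $\lambda>0$. This means $M>0$ and $v'\ge A^2/M$, and \eqref{A1} follows from \eqref{Av}.

Finally, apply Lemma~\ref{L32} with a function $\psi$ that equals $1$ on $[0,t-\tau]$ and decreases to $0$ at $t$. By \eqref{alpha} we may replace $w^2$ and $w$ by $\al w^2$ and $\al w$. Let $\e\to0$, then let $\tau\to0$ at a Lebesgue point $t$ of $M$, and use $\theta v\le A$. The result is \eqref{A2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
(i) Let $N=\Hh$ and $a_0=\Cp(U)>0$. Suppose that
\begin{equation}\label{contra}
\int_{\pa U}(H-n)_+<\eta\,\xi(a_0)\qquad\text{for some }\eta<1 .
\end{equation}
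Fix $a_1>a_0$ and $T>\log(a_1/a_0)$, and apply Lemma~\ref{L41} with $\theta$ close to $n$. For $a_0\le a\le a_1$ define
\begin{gather}
t(a)=\inf\{\,t\colon A(t)>a\,\},\\
\varPsi(a)=\int_{\pa U}(H-\theta)_++\frac{2(n-\theta)}\theta a_1+\int_0^{t(a)}\bigl\{\tfrac{n-1}nM+(n-2)A\bigr\}.
\end{gather}
Since $A(t)\ge a_0e^t$, we have $t(a_0)=0$ and $t(a_1)<T$.

Let $a<a'$. Almost everywhere between $t(a)$ and $t(a')$ we have $a<A\le a'$ and, by \eqref{A2}, $M\le\varPsi(a')$. The increment of a monotone function is at least the integral of its derivative. So \eqref{A1} gives
\begin{equation}
t(a')-t(a)\le\frac{a'-a}{a+\theta a^2/\varPsi(a')}.
\end{equation}
Hence $t$ and $\varPsi$ are Lipschitz. With $x=\varPsi/a$ we have, almost everywhere,
\begin{equation}\label{ode}
a\,t'\le\frac x{x+\theta},\qquad
a\,(\log\varPsi)'\le\frac{\frac{n-1}nx+n-2}{x+\theta}\le\frac n\theta\,\varGamma(x),
\end{equation}
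where
\begin{equation}
\varGamma(x)=\frac{\frac{n-1}nx+n-2}{x+n}.
\end{equation}
The function $\varGamma$ is increasing and less than $1$. For spheres $\xi(a)/a=n(\coth r-1)$, and
\begin{equation}
a\,(\log\xi)'=\frac{(n-1)\coth r-1}{n\coth r}=\varGamma\Bigl(\frac{\xi(a)}a\Bigr).
\end{equation}
Therefore $a\,(\log(\varPsi/\xi))'\le n/\theta-1$ as long as $\varPsi\le\xi$. As $\theta\to n$, the initial value $\varPsi(a_0)$ tends to the left-hand side of \eqref{contra}. We conclude that $\varPsi\le\eta\,\xi$ on all of $[a_0,a_1]$, if $\theta$ is close enough to $n$.

Now let $t\downarrow t(a_1)$ in \eqref{A3} and use the first inequality in \eqref{ode}:
\[
W(a_1)\le\abs{\pa U}+\int_{a_0}^{a_1}a\,t'(a)\,da
\le\abs{\pa U}+\int_{a_0}^{a_1}\frac{\eta\,\xi(a)}{\eta\,\xi(a)+\theta a}\,da .
\]
We may let $\theta\to n$ on the right-hand side, and the resulting inequality holds for every $a_1>a_0$. Since $\xi(a)/a\to0$, the quotient of its integrand and $W'(a)$ tends to $\eta<1$ as $a\to\infty$. This contradicts \eqref{W}.

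(ii) Let $N=\R$. Identify $\R$ with a tangent space of $\Hh$ and apply (i) to $U_\tau=\exp(\tau U)$. The inverse of the exponential map is $1$-Lipschitz, so $\Cp(U_\tau)\ge\tau^n\Cp(U)$. Dividing by $\tau^{n-1}$ and letting $\tau\to0$ yields the Euclidean inequality.
\end{proof}

\section{The hull and its parallel sets}

From now on $N$ is either of the two spaces, and $\Om$ is as in Theorem~\ref{T1}. The last assertion of the following lemma is a strict interior approximation of the kind studied in \cite{Sc}.

\begin{lem}\label{L51}
There is a bounded open set $D\supset\Om$ of finite perimeter such that
\begin{equation}\label{hull}
P(D)-\Hi\abs D\le P(F)-\Hi\abs F\qquad\text{for all bounded }F\supset\Om .
\end{equation}
Every ball centred in $K=N\setminus D$ meets $K$ in a set of positive measure. Moreover, there are open sets $U_i\Subset D$ with $P(U_i)\to P(D)$ such that each compact subset of $D$ lies in all but finitely many $U_i$.
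\end{lem}

\begin{proof}
Let $\Om\subset B_{r_0}$. Since $\Delta r>\Hi$, the divergence theorem shows that intersecting a bounded set with $B_{r_0}$ does not increase $P-\Hi\abs\cdot$. So a minimizer $D$ exists by compactness. It satisfies
\begin{equation}\label{out}
P(D)\le P(F)\qquad\text{for all bounded }F\supset D .
\end{equation}

Let $K$ be the closed set of all $x$ for which $m(r)=\abs{B_r(x)\setminus D}$ is positive for every $r>0$. Taking $F=D\cup B_r(x)$ in \eqref{out} gives $P(B_r(x)\setminus D)\le2m'(r)$ for almost every $r$. With the isoperimetric inequality we deduce
\begin{equation}\label{dens}
\abs{B_r(x)\setminus D}\ge c\,r^{n+1}\qquad\forall\,x\in K,\ 0<r<1,
\end{equation}
where $c>0$. By the Lebesgue density theorem, $D$ and $N\setminus K$ differ by a null set. We replace $D$ by the open set $N\setminus K$, which contains $\Om$.

Let $f_i$ be standard mollifications of the characteristic function of $D$, taken in the ball model if $N=\Hh$. By \eqref{dens}, $f_i\le1-c'$ on $K$ for some $c'>0$. We also have
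\[
\int_0^1P(\{f_i>\tau\})\,d\tau=\int\abs{\nabla f_i}\to P(D).
\]
By lower semicontinuity and Fatou's lemma, $\liminf P(\{f_i>\tau\})=P(D)$ for almost every $\tau\in(0,1)$. Choose such a $\tau>1-c'$ and let $U_i$ be a suitable subsequence of the sets $\{f_i>\tau\}$.
\end{proof}

Define
\begin{equation}
d=\dist(\cdot,K),\qquad D_t=\{d>t\}.
\end{equation}
The function $d$ is a minimum of distance functions, so it is locally semiconcave in $D$. By Alexandrov's theorem \cite[Section 6.4]{EG} it has a second order Taylor expansion at almost every point of $D$. The corresponding Hessian $\mathcal A$ is the density of the absolutely continuous part of the measure $\nabla^2d$, and the singular part is negative semidefinite. Since $d$ is affine along shortest geodesics to $K$,
\begin{equation}\label{Ann}
\mathcal A(\nabla d,\nabla d)=0\qquad\text{almost everywhere in }D .
\end{equation}

\begin{lem}\label{L52}
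We have $-\Delta d\ge\Hi$ in $D$ in the sense of measures.
\end{lem}

\begin{proof}
It suffices to consider a point $x\in D$ at which $d$ has a second order expansion. Let $t=d(x)$, let $y\in K$ be the nearest point, and let $S$ be the restriction of $-\mathcal A$ to $\nabla d^\perp$. By \eqref{Ann} we have to show $\tr S\ge\Hi$.

Suppose not, and choose a symmetric form $S'>S$ with $\tr S'<\Hi$. Let $\varSigma$ be a small piece of hypersurface through $x$ whose normal at $x$ is $-\nabla d$ and whose second fundamental form at $x$ is $S'$. Then $d>t$ on $\varSigma\setminus\{x\}$.

From $d\le\dist(\cdot,y)$ we get $S'>S\ge-\bar H(t)/n$. Hence $\varSigma$ has no focal point on the geodesic from $x$ to $y$, the point $y$ included. Along this geodesic the mean curvature of the parallel hypersurfaces satisfies $H'\le(\Hi^2-H^2)/n$, so it stays below $\Hi$.

Near $y$ the normal exponential map of $\varSigma$ is therefore a diffeomorphism. Let $t+\varrho$ be its normal coordinate. On a small closed ball $\bar B$ centred at $y$ we then have
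\[
\abs{\nabla\varrho}=1,\qquad\Delta\varrho<\Hi,\qquad\varrho(y)=0 .
\]
Since $d$ is $1$-Lipschitz, all points of $\bar B\setminus\{y\}$ with $\varrho\le0$ belong to $D$.

For small $\delta>0$, the set $Y=K\cap B\cap\{\varrho<\delta\}$ is thus compactly contained in $B$, and $\abs Y>0$ by Lemma~\ref{L51}. For almost every such $\delta$, the divergence theorem on $Y$ gives
\[
P(D\cup Y)-P(D)\le\int_Y\Delta\varrho<\Hi\abs Y ,
\]
contrary to \eqref{hull}.
\end{proof}

Let $\mu=-\Delta d$, a non-negative measure on $D$. From here on $A$ denotes the non-increasing, right-continuous function
\begin{equation}
A(t)=\mu(D_t),\qquad t>0 .
\end{equation}
For $\psi\in C^1_c((0,\infty))$ we have
\[
\int\psi(d)\,d\mu=\int_D\psi'(d)=\int_0^\infty\psi'(t)P(D_t)\,dt .
\]
Hence $A(t)=P(D_t)=\mathcal H^n(\{d=t\})$ for almost every $t$.

\begin{lem}\label{L53}
For almost every $t>0$,
\begin{equation}\label{par}
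A(t)+\int_0^t\{\Hi A+\xi(A)\}\le P(D).
\end{equation}
\end{lem}

\begin{proof}
Let $d_j$ be the average of $d\circ g$ over the isometries $g$ of $N$, taken with respect to smooth probability densities whose supports shrink to the identity. The $d_j$ are smooth, because the isometry group acts transitively. Moreover $\abs{\nabla d_j}\le1$, $d_j\to d$ uniformly, and $\nabla d_j\to\nabla d$ in $L^1$. On any compact subset of $D$ we have, for large $j$,
\begin{equation}\label{dj}
-\Delta d_j\ge\Hi,\qquad\nabla^2d_j\le\mathcal A_j ,
\end{equation}
where the averages $\mathcal A_j$ of $g^*\mathcal A$ converge to $\mathcal A$ in $L^1_{\rm loc}(D)$.

(i) We claim that
\begin{equation}\label{ACp}
A(t)\le\Cp(D_t)\le P(D)\qquad\forall\,t>0 .
\end{equation}
Let $F\supset D_t$ be a bounded set of finite perimeter, and let $i$ be so large that $U_i\supset D_t$. For large $j$,
\[
\int_{D_t}(-\Delta d_j)\le\int_{F\cap U_i}(-\Delta d_j)\le P(F\cap U_i).
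\]
Since $D_t$ is open, $A(t)\le P(F\cap U_i)$. By \eqref{sub}, lower semicontinuity and \eqref{out},
\[
\limsup_{i\to\infty}P(F\cap U_i)\le P(F)+P(D)-P(F\cup D)\le P(F).
\]
This proves \eqref{ACp}.

(ii) Where $\nabla d_j\ne0$, let $\nu_j=-\nabla d_j/\abs{\nabla d_j}$ and $H_j=\Div\nu_j$. Then
\[
H_j\abs{\nabla d_j}=-\Delta d_j+\nabla^2d_j(\nu_j,\nu_j),
\]
and \eqref{dj} implies
\begin{equation}
(H_j-\Hi)_+\abs{\nabla d_j}\le(-\Delta d_j-\Hi)+\Hi(1-\abs{\nabla d_j})+\abs{\mathcal A_j(\nu_j,\nu_j)} .
\end{equation}
The last two terms tend to $0$ in $L^1_{\rm loc}(D)$, in view of \eqref{Ann}.

Let $0\le\psi\in C^1_c((0,\infty))$ and $\tau_j=\sup\abs{d_j-d}$. For almost every $t$ in the support of $\psi$, the set $\{d_j>t\}$ is bounded and smooth by Sard's theorem, and it contains $D_{t+\tau_j}$. Theorem~\ref{T2}, \eqref{ACp} and the coarea formula now give
\begin{equation}
\begin{aligned}
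\int_0^\infty\psi(t)\,\xi(A(t+\tau_j))\,dt
&\le\int_{\{\nabla d_j\ne0\}}\psi(d_j)(H_j-\Hi)_+\abs{\nabla d_j}\\
&\le\int_D\bigl\{\psi'(d_j)\abs{\nabla d_j}^2-\Hi\psi(d_j)\bigr\}+o(1).
\end{aligned}
\end{equation}
In the limit we obtain $-A'\ge\Hi A+\xi(A)$ in the sense of distributions on $(0,\infty)$. Together with $A\le P(D)$ this yields \eqref{par}.
\end{proof}

We now determine how $\Om$ lies relative to the parallel sets. Put
\begin{equation}
a(t)=\mathcal H^n(\Om\cap\{d=t\}),\qquad b(t)=\mathcal H^n(\pa\Om\cap\{d\le t\}),
\end{equation}
and
\begin{equation}\label{q}
q(t)=\Cp(\Om)-\int_0^t\{\xi(A)+\Hi a\},\qquad p=\min(A,q).
\end{equation}

\begin{lem}\label{L54}
For almost every $t>0$,
\begin{equation}\label{ab}
a\le p\qquad\text{and}\qquad b\ge a+\Cp(\Om)-p .
\end{equation}
\end{lem}

\begin{proof}
Let $E$ be a set of finite perimeter with $\Om\subset E\subset D$. Define $a_E$ and $b_E$ like $a$ and $b$, using the reduced boundary of $E$. For almost every $t$, the level set $\{d=t\}$ meets this boundary in an $\mathcal H^n$-null set, and
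\begin{equation}\label{union}
P(E\cup D_t)\le b_E(t)+A(t)-a_E(t),\qquad
\abs D-\abs{E\cup D_t}=\int_0^t(A-a_E).
\end{equation}
Inserting $F=E\cup D_t$ in \eqref{hull} and using \eqref{par}, we obtain
\begin{equation}\label{bE}
b_E(t)-a_E(t)\ge\int_0^t\{\xi(A)+\Hi a_E\}.
\end{equation}

For $E=\Om$ this says $b-a\ge\Cp(\Om)-q$. Also $\Cp(\Om)\le P(\Om\cup D_t)\le b+A-a$ by \eqref{union}. These two estimates give the second inequality in \eqref{ab}.

By \eqref{sub} and \eqref{out}, intersection with $D$ does not increase the perimeter of a bounded set. Hence, by compactness, there is a set $E^*$ with
\begin{equation}\label{Estar}
\Om\subset E^*\subset D,\qquad P(E^*)=\Cp(\Om).
\end{equation}
Since $a\le a_{E^*}$ and $b_{E^*}\le\Cp(\Om)$, inequality \eqref{bE} for $E^*$ shows $a\le q$. The inequality $a\le A$ is clear.
\end{proof}

\section{The eigenvalue estimate}

Let $B=B_R$ be the ball in Theorem~\ref{T1}. A constant test function shows that
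\begin{equation}
\lambda_1(B,\s)=-k^2\qquad\text{with }k>0 .
\end{equation}
The first eigenfunction is positive and radial. It extends to a positive radial solution $\phi$ of $\Delta\phi=k^2\phi$ on $N$, and $s=\phi'/\phi$ satisfies
\begin{equation}\label{Riccati}
s'=k^2-s^2-\bar Hs,\qquad s(0)=0,\qquad s(R)=\s .
\end{equation}

\begin{lem}\label{L61}
The function $s$ is strictly increasing, and for all $r>0$
\begin{equation}\label{Theta}
\varTheta:=(k^2-s^2)\Bigl(1-\frac\Hi{\bar H}\Bigr)-2s(\s-s)>0 .
\end{equation}
\end{lem}

\begin{proof}
We have $s'(0)=k^2/(n+1)>0$. At a first zero of $s'$ we would have $s''=-\bar H's>0$, which is impossible. Thus $s'>0$, that is,
\begin{equation}\label{sH}
k^2-s^2>\bar Hs .
\end{equation}
In particular $s<s_\infty$, where $s_\infty>0$ is defined by $s_\infty^2+\Hi s_\infty=k^2$. Hence also $\s<s_\infty$.

By \eqref{Hbar} and \eqref{Riccati}, the positive function $y=s+\frac12\bar H$ satisfies
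\begin{equation}
y'+y^2=k^2+\tfrac14\Hi^2+\frac{n-2}{4n}(\bar H^2-\Hi^2)\ge\bigl(s_\infty+\tfrac12\Hi\bigr)^2 .
\end{equation}
Since $y\to\infty$ as $r\to0$, it cannot drop below $s_\infty+\frac12\Hi$. Therefore $\bar H-\Hi\ge2(s_\infty-s)$, and \eqref{sH} gives
\[
(k^2-s^2)\Bigl(1-\frac\Hi{\bar H}\Bigr)>s(\bar H-\Hi)\ge2s(s_\infty-s)>2s(\s-s).\qedhere
\]
\end{proof}

Define a function $\mathcal E$ by $\mathcal E(\abs{S_r})=s(r)\abs{S_r}$. By \eqref{Riccati} it is of class $C^1$ on $[0,\infty)$, and
\begin{equation}\label{Eprime}
\mathcal E'(\abs{S_r})=\frac{k^2-s^2}{\bar H}>0\qquad\forall\,r>0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
(i) Write $C=\Cp(\Om)$ and $t_*=\max d$. The function $q$ in \eqref{q} is Lipschitz and strictly decreasing on $[0,t_*]$, and it is non-negative by \eqref{ab}. Define $r(t)$ by $\abs{S_{r(t)}}=q(t)$. Then $r(t)>0$ for $t<t_*$, and $r(0)\le R$. In what follows $s$, $\bar H$ and $\varTheta$ are evaluated at $r(t)$.

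Our test function is
\begin{equation}
u=\f(d),\qquad\f(t)=\exp\Bigl(-\int_0^ts\Bigr).
\end{equation}
It is positive and Lipschitz, and in general it is not constant on $\pa\Om$. By \eqref{Ray} it suffices to prove
\begin{equation}
J:=\int_\Om\bigl(\abs{\nabla u}^2+k^2u^2\bigr)-\s\int_{\pa\Om}u^2\le0 .
\end{equation}

The coarea formula and Fubini's theorem give
\begin{equation}
J=\int_0^{t_*}\f^2\bigl\{(s^2+k^2)a-2\s sb\bigr\}\,dt-\s\f(t_*)^2\abs{\pa\Om}.
\end{equation}
We estimate $b$ by \eqref{ab}, use $\abs{\pa\Om}\ge C$, and insert the identity
\[
\frac d{dt}\bigl[\f^2(\mathcal E(q)-\s C)\bigr]=\f^2\bigl\{\mathcal E'(q)q'-2s^2q+2\s sC\bigr\}.
\]
The result is
\begin{equation}\label{J1}
\begin{aligned}
J\le{}&\mathcal E(C)-\s C-\f(t_*)^2\mathcal E(q(t_*))\\
&+\int_0^{t_*}\f^2\bigl\{(s^2+k^2)a+2\s s(p-a)-2s^2q+\mathcal E'(q)q'\bigr\}\,dt .
\end{aligned}
\end{equation}

Since $p\le A$ and $p\le q$, the monotonicity of $\xi$ and \eqref{xi} imply
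\begin{equation}
\zeta:=\xi(A)-(\bar H-\Hi)\,p\ge0 .
\end{equation}
By \eqref{q},
\begin{equation}\label{qprime}
-q'=\bar Hp-\Hi(p-a)+\zeta .
\end{equation}
Substituting this and \eqref{Eprime} in \eqref{J1}, we arrive at
\begin{equation}\label{J2}
\begin{aligned}
J\le{}&-\bigl(\s-s(r(0))\bigr)C-\f(t_*)^2\mathcal E(q(t_*))\\
&-\int_0^{t_*}\f^2\bigl\{\varTheta\,(p-a)+2s^2(q-p)+\mathcal E'(q)\,\zeta\bigr\}\,dt .
\end{aligned}
\end{equation}
Every term on the right-hand side is non-positive, by Lemmas~\ref{L54} and \ref{L61}. Hence $\lambda_1(\Om,\s)\le-k^2$.

(ii) Suppose that $\lambda_1(\Om,\s)=-k^2$. Then $J\ge0$, so all terms in \eqref{J2} vanish. This means $r(0)=R$ and $q(t_*)=0$, and that $a=p=q$ and $\zeta=0$ almost everywhere in $(0,t_*)$. Now \eqref{qprime} reads $q'=-\bar Hq$. Thus $r(t)=R-t$ and $t_*=R$, and
\begin{equation}
\abs\Om=\int_0^Ra=\int_0^R\abs{S_{R-t}}\,dt=\abs B .
\end{equation}
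The set $E^*$ in \eqref{Estar} has perimeter $\abs{\pa B}$ and volume at least $\abs\Om=\abs B$. By the isoperimetric inequality it is, up to a null set, a ball congruent to $B$, and $\abs{E^*\setminus\Om}=0$. Since $\Om$ has a Lipschitz boundary, it coincides with this ball.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 51--85.

\bibitem{ACW} B. Andrews, X. Chen and Y. Wei, \emph{Volume preserving flow and Alexandrov--Fenchel type inequalities in hyperbolic space}, J. Eur. Math. Soc. \textbf{23} (2021), 2467--2509.

\bibitem{AFK} P. R. S. Antunes, P. Freitas and D. Krej\v ci\v r\'\i k, \emph{Bounds and extremal domains for Robin eigenvalues with negative boundary parameter}, Adv. Calc. Var. \textbf{10} (2017), 357--379.

\bibitem{BDS} V. B\"ogelein, F. Duzaar and C. Scheven, \emph{A sharp quantitative isoperimetric inequality in hyperbolic $n$-space}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 3967--4017.

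\bibitem{BFNT} D. Bucur, V. Ferone, C. Nitsch and C. Trombetti, \emph{A sharp estimate for the first Robin--Laplacian eigenvalue with negative boundary parameter}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. \textbf{30} (2019), 665--676.

\bibitem{CL} D. Chen and S. Li, \emph{Sharp estimates for the Robin Laplacian under a perimeter constraint in hyperbolic space}, arXiv:2602.07510.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, Boca Raton, 1992.

\bibitem{FS} A. Freire and F. Schwartz, \emph{Mass-capacity inequalities for conformally flat manifolds with boundary}, Comm. Partial Differential Equations \textbf{39} (2014), 98--119.

\bibitem{FK} P. Freitas and D. Krej\v ci\v r\'\i k, \emph{The first Robin eigenvalue with negative boundary parameter}, Adv. Math. \textbf{280} (2015), 322--339.

\bibitem{GWZ} C. Gao, Y. Wei and R. Zhou, \emph{Weinstock inequalities for outward-minimizing domains}, arXiv:2608.11841.

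\bibitem{GWW} Y. Ge, G. Wang and J. Wu, \emph{Hyperbolic Alexandrov--Fenchel quermassintegral inequalities II}, J. Differential Geom. \textbf{98} (2014), 237--260.

\bibitem{Ge} C. Gerhardt, \emph{Inverse curvature flows in hyperbolic space}, J. Differential Geom. \textbf{89} (2011), 487--527.

\bibitem{GS} M. Ghomi and J. Spruck, \emph{Minkowski inequality in Cartan--Hadamard manifolds}, arXiv:2206.06554.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{GL} P. Guan and J. Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{HW} P.-K. Hung and M.-T. Wang, \emph{Inverse mean curvature flows in the hyperbolic 3-space revisited}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 119--126.

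\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, Cambridge, 2012.

\bibitem{PW} L. E. Payne and H. F. Weinberger, \emph{Some isoperimetric inequalities for membrane frequencies and torsional rigidity}, J. Math. Anal. Appl. \textbf{2} (1961), 210--216.

\bibitem{Sc} T. Schmidt, \emph{Strict interior approximation of sets of finite perimeter and functions of bounded variation}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2069--2084.

\bibitem{Vi} A. V. Vikulova, \emph{Parallel coordinates in three dimensions and sharp spectral isoperimetric inequalities}, Ric. Mat. \textbf{71} (2022), 41--52.

\bibitem{WWZ} X. Wang, Y. Wei and T. Zhou, \emph{Shifted inverse curvature flows in hyperbolic space}, Calc. Var. Partial Differential Equations \textbf{62} (2023), Paper No. 93.

\end{thebibliography}

\end{document}
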